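\documentclass[12pt, a4paper]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\theoremstyle{plain}
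\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{On the discrete Nahm equations and the ADHM construction for
LeBrun's self-dual manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The discrete Nahm equations are the circle-invariant form of the
ADHM equations on the four-sphere. We enlarge them by a second kind of step,
attached to a point of hyperbolic space.

We prove that the periodic solutions of the enlarged system classify all
unitary instantons, of every rank and topological type, on LeBrun's self-dual
metrics on the connected sum of $n$ complex projective planes. This extends
the ADHM theorem from the cases $n=0,1$ to every $n$. It also yields a Nahm
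transform for $U(N)$ hyperbolic monopoles with integral masses and Dirac
singularities, whose evolution is described by spectral curves in
$\IP_1\times\IP_1$.

\vspace{12pt}
\noindent AMS Classification scheme numbers 53C07, 53C28, 14D21, 39A36
\end{abstract}

\section{Introduction}

The ADHM theorem \cite{ADHM} reduces the instanton equations on $S^4$ to
linear algebra. Its circle-invariant part is the discrete Nahm (DN) system of
Braam and Austin \cite{BA}, which describes monopoles on hyperbolic space
$H^3$. Murray and Singer \cite{MS} showed that this system is governed by the
quadric $Q=\IP_1\times\IP_1$, the compactified space of oriented geodesics of
$H^3$. They asked what other discrete systems can be obtained by generalizing
their construction.

The four-sphere is the first member of an infinite family of self-dual
manifolds whose twistor spaces map rationally to $Q$. These are LeBrun's
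metrics on the connected sum of $n$ projective planes \cite{LB}. We shall find
the corresponding generalization of the DN system, and prove that it produces
every instanton on these manifolds exactly once. No symmetry or genericity is
assumed of the instanton. As far as we know, $S^4$ and the Fubini--Study plane
were the only compact simply connected four-manifolds for which such a theorem
was available.

\subsection{LeBrun metrics}

Give $Q$ homogeneous coordinates $w=(w_0,w_1)$ and $z=(z_0,z_1)$, and identify
$H^3$ with the positive hermitian $2\times2$ matrices $p$ of determinant one.
The geodesics through $p$ form a curve $\Pi_p\subset Q$ with equation
$$P_p(w,z):=\sum p_{st}z_sw_t=0.$$
It is disjoint from the anti-diagonal $z=\bar w$.

Fix distinct points $p_1,\ldots,p_n$ of $H^3$, with $n\geq1$. Write
$P_j=P_{p_j}$, $\Pi_j=\Pi_{p_j}$, and $d_j$ for the distance to $p_j$. LeBrun's
metric is
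$$
\lambda\, g_{H^3}+\lambda^{-1}\omega^2,\qquad
\lambda=1+\sum_j\frac1{e^{2d_j}-1},\qquad d\omega=*d\lambda,
$$
on a circle bundle over $H^3-\{p_1,\ldots,p_n\}$. Its conformal class extends
to a compact manifold $X$, obtained by adding a fixed point of the circle over
each $p_j$ and a fixed sphere at infinity. The manifold $X$ is a connected sum
of $n$ projective planes, and the conformal class contains a metric of
positive scalar curvature \cite{LB}.

We orient $X$ so that its self-dual Weyl curvature vanishes. Then $H^2(X,\Z)$
has a basis $e_1,\ldots,e_n$ with $e_i\cdot e_j=-\delta_{ij}$. An {\em
instanton} is a hermitian vector bundle on $X$ with an anti-self-dual (ASD)
unitary connection.

\subsection{Discrete Nahm equations and discrete bows}

A {\em pencil} of linear maps is an expression $F(w)=F^0w_0+F^1w_1$. We write
$F^*(z)=(F^0)^*z_0+(F^1)^*z_1$, and use the same notation with $w$ and $z$
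interchanged. The Braam--Austin equations for matrices $b_r$, $c_r$ are
$$
b_{r-1}c_r=c_rb_r,\qquad [b_r^*,b_r]+c_r^*c_r-c_{r+1}c_{r+1}^*=0.
$$
If we put
$$
F_r(w)=\begin{pmatrix}w_0+b_rw_1\\ c_rw_1\end{pmatrix},\qquad
G_r^*(w)=\begin{pmatrix}-c_rw_1&\;w_0+b_{r-1}w_1\end{pmatrix},
$$
they become
\begin{equation}\label{DN}
G_r^*(w)F_r(w)=0,\qquad F_r^*(z)F_r(w)=G_{r+1}^*(w)G_{r+1}(z).
\end{equation}
So each site carries a matrix of bidegree $(1,1)$ on $Q$, factorized in two
ways. Up to conventions it is the matrix that defines the spectral curve in
\cite{MS}.

The new step replaces a matrix $P_j-B^*(z)B(w)$ by $P_j-B(w)B^*(z)$. We join
$n$ such steps and one DN step into a cycle.

\begin{definition}\label{bow}
A {\em discrete bow} consists of finite-dimensional complex vector spaces
$V_0,\ldots,V_n$, finite-dimensional hermitian spaces $W$ and $W_j^\pm$
($1\leq j\leq n$), isomorphisms
$$U_j:V_{j-1}\to W_j^-,\qquad T_j:V_j\to W_j^+,$$
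and pencils
$$B_j(w):W_j^-\to W_j^+,\qquad F(w):V_0\to W,\qquad G(z):V_n\to W.$$
These must satisfy
\begin{equation}\label{bow1}
G^*(w)F(w)=0,
\end{equation}
and there must exist $M_0(w,z),\ldots,M_n(w,z)$ such that
\begin{equation}\label{bow2}
\begin{aligned}
M_0&=F^*(z)F(w),& M_{j-1}&=U_j^*\big(P_j-B_j^*(z)B_j(w)\big)U_j,\\
M_n&=G^*(w)G(z),& M_j&=T_j^*\big(P_j-B_j(w)B_j^*(z)\big)T_j
\end{aligned}
\end{equation}
for $1\leq j\leq n$. An {\em equivalence} of discrete bows consists of linear
isomorphisms of the $V_j$ and unitary isomorphisms of $W$ and the $W_j^\pm$
which intertwine $U_j,T_j,B_j,F,G$.
\end{definition}

Adjoints are taken using auxiliary inner products on the $V_j$. The equations
do not depend on this choice. We put $k_j=\dim V_j$.

\subsection{Statement of results}

Let $Z$ be the twistor space of $X$, and let $L_\nu$ be the abelian instanton
with first Chern class $\nu$; half-integral $\nu$ are explained in
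\S\ref{notation}. Put
$$
\nu_j=\tfrac12(e_1+\cdots+e_j-e_{j+1}-\cdots-e_n),\qquad \ep=\nu_n=-\nu_0 .
$$
As recalled in \S\ref{divisors}, $Z$ carries holomorphic sections
\begin{equation}\label{sections}
\begin{aligned}
w_0,w_1&\in H^0(L_\ep(1)),& x_j&\in H^0(L_{\ep-e_j}(1)),\\
z_0,z_1&\in H^0(L_{-\ep}(1)),& y_j&\in H^0(L_{e_j-\ep}(1)),
\end{aligned}
\qquad x_jy_j=P_j(w,z).
\end{equation}
Given a discrete bow, form the bundles
\begin{equation}\label{VW}
\cV=\bigoplus_{j=0}^nV_j\otimes L_{\nu_j},\qquad
\cW=W\oplus\bigoplus_{j=1}^n\big(W_j^+\otimes L_{\nu_{j-1}+\ep}\;\oplus\;
W_j^-\otimes L_{\nu_j-\ep}\big).
\end{equation}
Define $\alpha:\cV(-1)\to\cW$ by giving the components of
$\alpha(v_0,\ldots,v_n)$ in $W$ and in $W_j^+\oplus W_j^-$:
\begin{equation}\label{alpha}
F(w)v_0+G(z)v_n,\qquad
\begin{pmatrix}B_j(w)&x_j\\ y_j&B_j^*(z)\end{pmatrix}
\begin{pmatrix}U_jv_{j-1}\\ T_jv_j\end{pmatrix}.
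\end{equation}
The bow is {\em non-degenerate} if $\alpha$ is injective at every point of
$Z$. In that case, for $m\in X$ let $E_m\subset\cW_m$ be the orthogonal
complement of the images of $\alpha$ along the twistor line over $m$. Give $E$
the connection obtained by projection from $\cW$.

\begin{theorem}\label{th1}
For every non-degenerate discrete bow, $E$ is an instanton on $X$ with
$$
\rk E=\dim W-k_0-k_n,\quad c_1(E)=\sum_j(k_{j-1}-k_j)e_j,\quad
-\ch_2(E)=\tfrac12(k_0+k_n).
$$
Every instanton on $X$ is isomorphic to one of these. Every isomorphism
between two of these instantons is induced by a unique equivalence of the
discrete bows.
\end{theorem}

By Uhlenbeck's removable singularity theorem, the same data give all
finite-action instantons on LeBrun's scalar-flat K\"ahler metrics on $\C^2$
blown up at $n$ collinear points.

An instanton with a lift of the circle action reduces to a solution of the
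Bogomolny equations on $H^3-\{p_1,\ldots,p_n\}$. The weights of the action over
the fixed sphere are the masses, that is, the eigenvalues of the Higgs field at
infinity. The weights over $p_j$ are the charges of a Dirac singularity there.
Following \cite{At,Kr,Na}, we take such equivariant instantons as the
definition of {\em singular hyperbolic monopoles with integral masses}.

Call a discrete bow {\em graded} if all its spaces are orthogonally
$\Z$-graded, $G$ has degree one, and the other maps have degree zero. We add a
subscript $r$ for the part of degree $r$. The cycle then unrolls into a chain
$$
\ldots,\;M_{n,r-1},\;M_{0,r},\;M_{1,r},\;\ldots,\;M_{n,r},\;M_{0,r+1},\;\ldots
$$
in which each DN step is followed by $n$ steps of the new kind.

\begin{theorem}\label{th2}
Gauge equivalence classes of singular hyperbolic $U(N)$-monopoles with integral
masses correspond bijectively to graded equivalence classes of non-degenerate
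graded discrete bows with $\dim W=N+k_0+k_n$. The mass $r$ has multiplicity
$$N_r=\dim W_r-k_{0,r}-k_{n,r-1},$$
and its eigenbundle at infinity has degree $k_{0,r}-k_{n,r-1}$. The charge $r$
occurs at $p_j$ with multiplicity
$$N_r+(k_{j,r}-k_{j-1,r})-(k_{j,r-1}-k_{j-1,r-1}).$$
\end{theorem}

Let $S_{j,r}$ be the divisor of $\det M_{j,r}$ in $Q$, and let $\cL_{j,r}$ be
the cokernel of $M_{j,r}:V_{j,r}\otimes\cO(-1,-1)\to V_{j,r}\otimes\cO$. The
last theorem extends the description of the DN evolution in \cite{MS}.

\begin{theorem}\label{th3}
For a non-degenerate graded discrete bow, the curves $S_{j,r}$ do not meet the
anti-diagonal, and the following hold.
\begin{quote}
(a) If $r$ is not a mass, then $S_{0,r}=S_{n,r-1}$ and
$\cL_{0,r}\cong\cL_{n,r-1}(1,-1)$.

(b) $S_{j,r}=S_{j-1,r}+(k_{j,r}-k_{j-1,r})\Pi_j$.

(c) Suppose that $k_{j,r}=k_{j-1,r}=k>0$, and that $S=S_{j,r}$ is smooth and
different from $\Pi_j$. Then
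$\cL_{j,r}\cong\cL_{j-1,r}(-1,0)\otimes\cO_S(\Gamma)$ for an effective divisor
$\Gamma\leq S\cap\Pi_j$ of degree $k$.
\end{quote}
\end{theorem}

The proof of Theorem~\ref{th1} has two parts. In \S\ref{spinors} we use
harmonic spinors and a matrix Laplace equation to embed a given instanton in a
larger one. In \S\ref{complete} we show that, for the chain of classes $\nu_j$,
the larger instanton is the sum of line bundles (\ref{VW}). Theorems~\ref{th2}
and \ref{th3} are proved in \S\ref{monopoles}.

\subsection{Relation to earlier work on monopoles and instantons}

The case $n=1$ is the Fubini--Study metric, where monad constructions are due
to Buchdahl \cite{Bu1} and Donaldson \cite{Do2}; see also King \cite{Ki}. For
general $n$, Buchdahl \cite{Bu2} identified framed instantons with framed
holomorphic bundles on a blow-up of $\IP_2$, and such bundles have monad
descriptions \cite{Bu3}. Matuschke \cite{Ma} studied this correspondence on the
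twistor space. These results parametrize the moduli space, but the passage from
the holomorphic bundle to the connection relies on an existence theorem for a
nonlinear partial differential equation. In Theorem~\ref{th1} the connection is
given by orthogonal projection, as on $S^4$.

The shape of the matrix in (\ref{alpha}) is borrowed from the constructions of
Kronheimer and Nakajima \cite{KN} on ALE spaces and of Cherkis \cite{Ch,CLS} on
multi-Taub-NUT spaces, and the word `bow' is Cherkis's. Those spaces are
non-compact and hyperk\"ahler. Here Nahm's equations along an interval are
replaced by a single DN step.

Without singularities, Theorem~\ref{th2} is due to Braam and Austin \cite{BA}
for $SU(2)$ and to Chan \cite{Chan} for $SU(N)$. Nash \cite{Na} developed the
twistor theory and spectral data of singular hyperbolic $SU(2)$-monopoles. We
know of no earlier Nahm description of them.

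The construction in \S\ref{spinors} is a differential-geometric form of
Horrocks's method of killing cohomology. It runs backwards an identity from the
flat ADHM calculus \cite{Os,CG}, which expresses products of zero modes as a
Laplacian. The use of a Laplacian to obtain positivity of a monad goes back to
the proofs for $S^4$ and the projective plane \cite{ADHM,Bu1}.

\section{Discrete bows and monads}

\subsection{Notation}\label{notation}

Fix a metric on $X$ with scalar curvature $R>0$. Let $\Sp^\pm$ be the spin
bundles and $J$ the quaternionic structure of $\Sp^+$. Then $Z=\IP(\Sp^+)$, the
real structure $\sigma$ is induced by $J$, the tautological bundle is
$\cO(-1)$, and $K_Z=\cO(-4)$.

Since $X$ is not spin, the transition functions of $\Sp^\pm$ and $\cO(1)$
satisfy the cocycle condition only up to sign. We call a bundle {\em odd} if it
has the same sign ambiguity, so that its product with $\Sp^\pm$ is an ordinary
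bundle. If the coordinates of $\nu\in H^2(X,{\mathbb R})$ all lie in $\Z$, or
all lie in $\Z+\frac12$, there is a unique rank one instanton $L_\nu$ with
$c_1=\nu$. It is odd in the second case.

An instanton $\cF$ pulls back to a holomorphic bundle on $Z$, denoted by the
same letter. When we write $\cF(d)$, it is understood that $\cF$ is odd exactly
when $d$ is odd. Put $\kappa(\cF)=-\ch_2(\cF)[X]$. We use the following
standard consequences of the Penrose transform, the Weitzenb\"ock formulae for
$R>0$, and the index theorem \cite{AHS,Hi}.
\begin{quote}
(H0) $H^0(Z,\cF)$ is the space of parallel sections, $H^2(Z,\cF)=H^3(Z,\cF)=0$,
and $\chi(\cF)=\rk\cF-2\kappa(\cF)$.

(H1) $\cF(-1)$ has cohomology only in degree one. This group is the kernel of
the Dirac operator on $\Sp^-\otimes\cF$, and has dimension
$\kappa(\cF)-\frac n8\rk\cF$.

(H2) $\cF(-2)$ has no cohomology.

(H3) $H^0(Z,\cF(1))$ is the space of sections of $\Hom(\Sp^+,\cF)$ which solve
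the twistor equation.
\end{quote}
Since $\kappa(L_\nu)$ is half the sum of the squares of the coordinates of
$\nu$, (H1) gives
\begin{equation}\label{van}
H^1(Z,L_\nu(-1))=0\iff\mbox{every coordinate of $\nu$ is $\pm\tfrac12$}.
\end{equation}

By (H3), a holomorphic section $s$ of $\Hom(\cF,\cF')(1)$ is a linear function
$s(\pi)$ of $\pi\in\Sp^+$. The formula $s^\dagger(\pi)=s(J\pi)^*$ defines a
holomorphic section of $\Hom(\cF',\cF)(1)$, and $s^{\dagger\dagger}=-s$.

\subsection{Divisors of degree one}\label{divisors}

LeBrun \cite[\S7]{LB} constructs $Z$ from the conic bundle
$$
\{xy=t^2P_1\cdots P_n\}\subset
\IP\big(\cO(n-1,1)\oplus\cO(1,n-1)\oplus\cO\big)\longrightarrow Q ;
$$
see also \cite{Po,Ho}. One takes small resolutions of the singular points, and
contracts the sections $x=t=0$ and $y=t=0$ to disjoint rational curves $C$ and
$\bar C=\sigma(C)$. The circle scales $x$ and $y$ inversely. We need the
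following features of this description. The degree of a line bundle on $Z$
means its degree on twistor lines.
\begin{quote}
(L1) The coordinates $w_0,w_1$ define sections of a line bundle of degree one
on $Z$. Their common zero scheme is $C$, and $[w]$ maps $\bar C$ isomorphically
onto $\IP_1$. The other coordinates are $z_s=w_s^\dagger$.

(L2) The rational map $(w,z):Z\dashrightarrow Q$ is circle-invariant. It maps a
twistor line lying over $p\in H^3$ isomorphically onto $\Pi_p$, and a twistor
line over the fixed sphere to a point of the anti-diagonal.

(L3) The divisor of $P_j(w,z)$ on $Z$ is the sum of two conjugate irreducible
divisors of degree one. One of them contains $C$ and is disjoint from $\bar C$.
Let $x_j$ be a section defining it, and put $y_j=x_j^\dagger$. Then
$x_1\cdots x_n$ and $w_0^{n-1}z_0$ are sections of isomorphic line bundles.

(L4) The circle fixes $C$ and $\bar C$ pointwise. It acts with weight one on
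the normal bundle of $\bar C$; this fixes the orientation of the circle.
\end{quote}
In particular $w$ and $x_j$ vanish on $C$, while $z$ and $y_j$ vanish on
$\bar C$.

\begin{lemma}
The basis $e_j$ and the scale of each $x_j$ can be chosen so that
(\ref{sections}) holds.
\end{lemma}

\noindent{\bf Proof} We have $H^1(Z,\cO)=H^2(Z,\cO)=0$, so every line bundle of
degree one has the form $L_\nu(1)$. If it has a section with reduced connected
divisor, the structure sequence of that divisor gives $H^1(L_{-\nu}(-1))=0$.
Then (\ref{van}) shows that the coordinates of $\nu$ are $\pm\frac12$.

Choose the signs of the $e_j$ so that $w$ has class $\ep$. Then $z$ has class
$-\ep$, and $x_j$ has class $\ep-\sum_{l\in I_j}e_l$ for some set $I_j$. This
set is not empty, because the bundles of $w$ and $x_j$ have degrees $1$ and $0$
on $\bar C$. By (L3) the $I_j$ partition $\{1,\ldots,n\}$, so after renumbering
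the basis we have $I_j=\{j\}$.

Next, $x_jy_j=cP_j$ for a constant $c\neq0$. On a twistor line through a point
of $C$, the linear forms $w_0,w_1,x_j$ share a zero. They are therefore
multiples $c_0s,c_1s,c's$ of one linear form $s$, with $(c_0,c_1)\neq0$. On this
line $x_jy_j=|c'|^2ss^\dagger$, and $P_j$ is a positive multiple of
$ss^\dagger$. Hence $c>0$, and we rescale $x_j$. QED

\subsection{Monads}

In a local orthonormal frame let $q_a:\Sp^+\to\Sp^-$ ($a=1,\ldots,4$) denote
Clifford multiplication, normalized so that $q_a^*q_b+q_b^*q_a=2\delta_{ab}$.

\begin{definition}
Let $\cV$ be an odd instanton. A {\em unitary monad} on $\cV$ is an instanton
$\cW$ together with a map $\cD:\Sp^+\otimes\cV\to\cW$ such that
\begin{equation}\label{monad}
\nabla_a\cD=\Xi q_a,\qquad \cD^*\cD=1\otimes h,
\end{equation}
for some $\Xi:\Sp^-\otimes\cV\to\cW$ and some positive definite endomorphism
$h$ of $\cV$.
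\end{definition}

The first condition is the twistor equation. It says that
$\alpha(\pi)=\cD(\pi\otimes\cdot)$ is holomorphic on $Z$. Put
$\beta=\alpha^\dagger$. Then $\beta(\pi)\alpha(\pi)$ is the matrix element of
$\cD^*\cD$ between the orthogonal spinors $\pi$ and $J\pi$. So the second
condition says that $\beta\alpha=0$ and that $\alpha$ is injective everywhere.
Thus we have a monad
\begin{equation}\label{AWB}
\cA:=\cV(-1)\stackrel{\alpha}{\longrightarrow}\cW
\stackrel{\beta}{\longrightarrow}\cV(1)=:\cB .
\end{equation}
Its cohomology is the pull-back of $E=(\im\cD)^\perp$, with the holomorphic
structure defined by the projected connection.

For the map (\ref{alpha}), the components of $\beta$ from $W$ to
$V_0\oplus V_n$, and from $W_j^+\oplus W_j^-$ to $V_{j-1}\oplus V_j$, are
\begin{equation}\label{beta}
\begin{pmatrix}F^*(z)\\ -G^*(w)\end{pmatrix},\qquad
\begin{pmatrix}U_j^*B_j^*(z)&-x_jU_j^*\\ y_jT_j^*&-T_j^*B_j(w)\end{pmatrix}.
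\end{equation}
Since $x_jy_j=P_j$, the summand $W_j^+\oplus W_j^-$ contributes to
$\beta\alpha$ only the two diagonal blocks
$$
-U_j^*\big(P_j-B_j^*(z)B_j(w)\big)U_j,\qquad
T_j^*\big(P_j-B_j(w)B_j^*(z)\big)T_j .
$$
The summand $W$ contributes the diagonal blocks $F^*(z)F(w)$ and
$-G^*(w)G(z)$, and the off-diagonal blocks $-G^*(w)F(w)$ and $F^*(z)G(z)$. The
map $Z\dashrightarrow Q$ is dominant, so $\beta\alpha=0$ is equivalent to
(\ref{bow1}) and (\ref{bow2}). A non-degenerate discrete bow therefore defines
a unitary monad.

\section{Monads and harmonic spinors}\label{spinors}

This section uses only that $X$ is compact and connected, that its self-dual
Weyl curvature vanishes, and that $R>0$.

\begin{proposition}\label{prop}
Let $\cV$ be an odd instanton. Up to isomorphism, unitary monads on $\cV$
correspond bijectively to triples $(E,\psi,f)$, where $E$ is an instanton,
$\psi:\Sp^-\otimes\cV\to E$ satisfies the Dirac equation
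$\sum_a(\nabla_a\psi)q_a=0$, and $f$ is a positive definite endomorphism of
$\cV$ such that
\begin{equation}\label{laplace}
\Big(\nabla^*\nabla+\frac R6\Big)f=4\rho,\qquad
\rho:=\tr_{\Sp^-}(\psi^*\psi).
\end{equation}
Here $E=(\im\cD)^\perp$, $f=h^{-1}$, and $\psi$ is the projection of $\Xi f$ to
$E$.
\end{proposition}

\noindent{\bf Proof} We first ignore the requirement that $\cW$ be ASD. Suppose
that $\cW$ has a unitary connection and that $\cD$ satisfies (\ref{monad}). Use
$\cD$ to write $\cW=E\oplus(\Sp^+\otimes\cV)$, with metric $1\oplus h$, and
write $\Xi=\binom{\psi h}{\Theta}$. We claim that
\begin{equation}\label{conn}
\nabla^\cW_a=\nabla_a+
\begin{pmatrix}0&\psi hq_a\\ -q_a^*\psi^*&\Theta q_a\end{pmatrix},\qquad
\Theta=-\frac12\sum_b(\nabla_bf)h\,q_b^*,
\end{equation}
where $\nabla$ is the direct sum connection.

The second column is the twistor equation. Compatibility with the metric then
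determines the lower left entry, and imposes the condition
$$h\Theta q_a+q_a^*\Theta^*h=\nabla_ah .$$
The stated $\Theta$ solves this, because $\nabla h=-h(\nabla f)h$. It is the
only solution. Indeed, suppose that
$\sum_b(K_bq_b^*q_a+K_b^*q_a^*q_b)=0$ for all $a$, with $K_b$ endomorphisms of
$\cV$. The trace over $\Sp^+$ gives $K_a=-K_a^*$, and the trace-free part gives
$K_b=K_b^*$. This proves the claim.

Conversely, take any hermitian bundle $E$ with unitary connection, any $\psi$,
and any $f>0$. Then (\ref{conn}) defines a unitary connection for which the
inclusion $\cD$ satisfies (\ref{monad}). It remains to decide when the curvature
$\Omega^\cW$ of (\ref{conn}) is ASD.

We use the following facts of spinor algebra. The $2$-form
$q_a^*q_b-q_b^*q_a$ is self-dual, and $q_aq_b^*-q_bq_a^*$ is ASD. Also
\begin{equation}\label{cliff}
\sum_aq_aq_b^*q_a=-2q_b,\qquad \sum_aq_a^*Kq_a=2\tr K
\quad(K\in{\rm End}\,\Sp^-).
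\end{equation}
Finally, for linear maps $K_a$ defined on $\Sp^-$,
\begin{equation}\label{crit}
K_aq_b-K_bq_a\mbox{ is ASD}\iff\sum_aK_aq_a=0 .
\end{equation}
To see (\ref{crit}), decompose $(K_a)$ according to
$\Sp^+\otimes\Sp^-\otimes\Sp^-=\Sp^+\oplus(\Sp^+\otimes S^2\Sp^-)$. By Schur's
lemma, the second summand contributes neither to the self-dual part of the form
nor to $\sum K_aq_a$. The first summand consists of the maps $K_a=\phi q_a^*$.
For these the form is $\phi(q_a^*q_b-q_b^*q_a)$ and $\sum K_aq_a=4\phi$.

The block of $\Omega^\cW_{ab}$ from $E$ to $E$ is
$$\Omega^E_{ab}-\psi h(q_aq_b^*-q_bq_a^*)\psi^* ,$$
which is ASD if and only if $E$ is an instanton. As $\Omega^\cW$ is
skew-adjoint, it is now enough to examine $\Omega^\cW\cD$. The Ricci identity
gives
$$
\Omega^\cW_{ab}\cD=\cD\,\Omega^{\Sp^+\otimes\cV}_{ab}
+(\nabla_a\Xi)q_b-(\nabla_b\Xi)q_a .
$$
The self-dual Weyl curvature vanishes and $\cV$ is ASD, so the self-dual part
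of $\Omega^{\Sp^+\otimes\cV}_{ab}$ is $\frac R{48}(q_a^*q_b-q_b^*q_a)$. (The
constant is the one that gives $R/4$ in the Lichnerowicz formula.) By
(\ref{crit}), $\Omega^\cW\cD$ is ASD if and only if
\begin{equation}\label{key}
\sum_a(\nabla_a\Xi)q_a+\frac R{12}\cD=0 .
\end{equation}

By (\ref{conn}) and (\ref{cliff}),
$$
\nabla_a\Xi=\begin{pmatrix}\nabla_a(\psi h)+\psi hq_a\Theta\\
\nabla_a\Theta-q_a^*\psi^*\psi h+\Theta q_a\Theta\end{pmatrix},\qquad
\sum_aq_a\Theta q_a=\sum_a(\nabla_af)h\,q_a .
$$
In the upper entry of $\sum(\nabla_a\Xi)q_a$ the terms containing $\nabla h$
and $\nabla f$ cancel, leaving $\sum(\nabla_a\psi)q_ah$. The lower entry is the
sum of
\begin{align*}
\sum_a(\nabla_a\Theta)q_a&=-\frac12\sum_{a,b}(\nabla_a\nabla_bf)h\,q_b^*q_a
+\frac12\sum_{a,b}(\nabla_bf)h(\nabla_af)h\,q_b^*q_a,\\
\sum_a\Theta q_a\Theta q_a&=-\frac12\sum_{a,b}(\nabla_bf)h(\nabla_af)h\,q_b^*q_a,\\
-\sum_aq_a^*\psi^*\psi hq_a&=-2\rho h .
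\end{align*}
Because $\cV$ is ASD, $\sum(\nabla_a\nabla_bf)q_b^*q_a=-\nabla^*\nabla f$. The
lower entry is therefore $(\frac12\nabla^*\nabla f-2\rho)h$. Thus (\ref{key})
is the Dirac equation together with (\ref{laplace}). QED

\vspace{8pt}
Since $R>0$, equation (\ref{laplace}) has a unique solution $f$ for each
$\psi$, and this solution is hermitian. We must find out when it is positive.
Take $\cV=\bigoplus V_j\otimes L_{\nu_j}$. Let $\cH_j(E)$ be the space of
solutions of the Dirac equation in $\Hom(\Sp^-\otimes L_{\nu_j},E)$. A solution
$\psi$ is then the same thing as a collection of linear maps
$\psi_j:V_j\to\cH_j(E)$.

\begin{lemma}\label{positive}
The solution of (\ref{laplace}) is positive definite everywhere if and only if
every $\psi_j$ is injective.
\end{lemma}

\noindent{\bf Proof} If $\psi_jv=0$, then the function $\langle fv,v\rangle$ is
annihilated by $\nabla^*\nabla+R/6$, so it vanishes. Hence positivity implies
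injectivity.

For the converse we adapt Hamilton's maximum principle for systems \cite{Ha}.
Let $u_l$ be the sum of the $l$ smallest eigenvalues of $f$. Given $m\in X$,
choose corresponding orthonormal eigenvectors $v_1,\ldots,v_l$ at $m$, and
extend them by parallel transport along the geodesics from $m$. The function
$u=\sum\langle fv_i,v_i\rangle$ satisfies $u\geq u_l$ near $m$, with equality at
$m$. Moreover
$$(\nabla^*\nabla+R/6)u=4\sum\langle\rho v_i,v_i\rangle\geq0\quad\mbox{at }m.$$
Taking $m$ to be a minimum point of $u_l$ gives $u_l\geq0$. By the strong
maximum principle, in Calabi's form for barriers \cite{Ca}, each $u_l$ is either
positive everywhere or identically zero. So $f$ is semi-definite of constant
rank, and $\cK=\ker f$ is a smooth subbundle.

Let $v$ be a local section of $\cK$. Differentiating $fv=0$ twice and pairing
with $v$, we find
$$
4\langle\rho v,v\rangle=\langle(\nabla^*\nabla f)v,v\rangle
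=-2\sum_a\langle f\nabla_av,\nabla_av\rangle .
$$
The left side is non-negative and the right side is non-positive, so both
vanish. Hence $\cK$ is parallel and $\psi$ vanishes on $\Sp^-\otimes\cK$. For
$i\neq j$ the bundle $L_{\nu_i-\nu_j}$ has no non-zero parallel section.
Therefore $\cK=\bigoplus K_j\otimes L_{\nu_j}$ with $K_j\subset\ker\psi_j$, and
$\cK=0$ if the $\psi_j$ are injective. QED

\section{Completeness of the construction}\label{complete}

Proposition~\ref{prop} shows that every non-degenerate discrete bow gives an
instanton. In this section we prove the rest of Theorem~\ref{th1}. Write
$\cA_j=L_{\nu_j}(-1)$ and $\cB_j=L_{\nu_j}(1)$. By (H1), for any instanton $E$,
\begin{equation}\label{index}
\dim\cH_j(E)=\dim H^1(Z,E\otimes\cB_j^{-1})=\kappa(E)+c_1(E)\cdot\nu_j .
\end{equation}

\subsection{From an instanton to a discrete bow}

Let $E$ be an instanton of rank $N$. Take $V_j=\cH_j(E)$, with any inner
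product, and let $\psi_j$ be the identity. By (\ref{index}),
$k_0+k_n=2\kappa(E)$. Lemma~\ref{positive} and Proposition~\ref{prop} provide a
unitary monad (\ref{AWB}) with cohomology $E$. Its middle term $\cW$ is an
instanton of rank $N+2\sum k_j$. We must show that $\cW$ splits as in
(\ref{VW}), and that $\alpha$ has the form (\ref{alpha}).

With $\cE=\cW/\alpha(\cA)$ we have exact sequences of holomorphic bundles
\begin{equation}\label{seq1}
0\to\cA\to\cW\to\cE\to0
\end{equation}
and
\begin{equation}\label{seq2}
0\to E\to\cE\to\cB\to0 .
\end{equation}

\begin{lemma}\label{connecting}
The connecting homomorphism of (\ref{seq2}) restricts to an isomorphism from
$V_j\subset H^0(\cB\otimes\cB_j^{-1})$ to $H^1(E\otimes\cB_j^{-1})$.
\end{lemma}

\noindent{\bf Proof} We have $H^0(\cW\otimes\cB_j^{-1})=0$ by (H1), and
$H^1(\cA\otimes\cB_j^{-1})=0$ by (H2). So $H^0(\cE\otimes\cB_j^{-1})=0$, and the
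map is injective. The dimensions agree by (\ref{index}). QED

\vspace{8pt}
The next lemma produces the line subbundles of $\cW$. It rests on the fact that
$y_j$ lies in the ideal sheaf generated by $z_0$ and $z_1$.

\begin{lemma}\label{split}
Let $1\leq j\leq n$ and $\Lambda=L_{\nu_{j-1}+\ep}$. There is a subspace
$W_j^+\subset H^0(\cW\otimes\Lambda^{-1})$ with the following properties.
\begin{quote}
(a) For $\xi\in W_j^+$ we have $\beta\xi=z_0v^0+z_1v^1+y_jv$, with
$v^0,v^1\in V_{j-1}$ and $v\in V_j$. The map $\xi\mapsto v$ is an isomorphism
onto $V_j$.

(b) Over $\bar C$, every $\xi\in W_j^+$ takes values in the image of $\alpha$.
\end{quote}
\end{lemma}

\noindent{\bf Proof} Let $\cI$ be the ideal sheaf of $\bar C$. By (L1) it has
the Koszul resolution
\begin{equation}\label{koszul}
0\to L_{2\ep}(-2)\to L_\ep(-1)^{\oplus2}
\xrightarrow{\;(z_0,z_1)\;}\cI\to0 .
\end{equation}
Tensor this with $E\otimes\Lambda^{-1}$. The first term has no cohomology, by
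(H2), and $L_\ep(-1)\otimes\Lambda^{-1}=\cB_{j-1}^{-1}$. Hence
\begin{equation}\label{IE}
H^0(\cI\otimes E\otimes\Lambda^{-1})=0,\qquad
H^1(\cI\otimes E\otimes\Lambda^{-1})\cong H^1(E\otimes\cB_{j-1}^{-1})^{\oplus2}.
\end{equation}

The sequence (\ref{seq2}) is locally split, so it stays exact after tensoring
with $\cI\otimes\Lambda^{-1}$. Let
$$
\partial:H^0(\cI\otimes\cB\otimes\Lambda^{-1})\to
H^1(\cI\otimes E\otimes\Lambda^{-1})
$$
be the connecting homomorphism. By (\ref{IE}), Lemma~\ref{connecting} and
naturality, $\partial$ maps the space of sections $z_0v^0+z_1v^1$, with
$v^0,v^1\in V_{j-1}$, isomorphically onto its target.

Now let $v\in V_j$. Since $y_j$ vanishes on $\bar C$, the product $y_jv$ is a
section of $\cI\otimes\cB\otimes\Lambda^{-1}$. So there are unique $v^0,v^1$ such
that $z_0v^0+z_1v^1+y_jv$ lies in $\ker\partial$. By (\ref{IE}) this section has
a unique lift $\eta\in H^0(\cI\otimes\cE\otimes\Lambda^{-1})$.

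We claim that $\eta$ lifts to a section of $\cW\otimes\Lambda^{-1}$. By
(\ref{seq1}), the obstruction lies in the image of
$$
H^1(\cI\otimes\cA\otimes\Lambda^{-1})\to H^1(\cA\otimes\Lambda^{-1}).
$$
We show that this map is zero on each summand
$\cA_i\otimes\Lambda^{-1}=L_{\nu_i-\nu_{j-1}-\ep}(-1)$.

If $i\geq j-1$, then $\nu_i-\nu_{j-1}-\ep=\sum_{l=j}^ie_l-\ep$ has all
coordinates $\pm\frac12$. The target vanishes by (\ref{van}).

If $i<j-1$, tensor (\ref{koszul}) with $\cA_i\otimes\Lambda^{-1}$. This time it
is the middle term that has no cohomology. Using Serre duality, we obtain
$$
H^1(\cI\otimes\cA_i\otimes\Lambda^{-1})\cong
H^2\big(L_{\nu_i-\nu_{j-1}+\ep}(-3)\big)\cong
H^1\big(L_{\nu_{j-1}-\nu_i-\ep}(-1)\big)^* .
$$
The class $\nu_{j-1}-\nu_i-\ep=\sum_{l=i+1}^{j-1}e_l-\ep$ again has all
coordinates $\pm\frac12$. So the source vanishes, and the claim is proved.

The lift $\xi$ of $\eta$ is unique, because $H^0(\cA\otimes\Lambda^{-1})=0$. It
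therefore depends linearly on $v$. Let $W_j^+$ be the space of these lifts. Then
(a) holds by construction, and (b) holds because $\eta$ vanishes on $\bar C$.
QED

\vspace{8pt}
The facts used in this proof are unchanged if we interchange
$(w,x_j,C)$ with $(z,y_j,\bar C)$, change the signs of the $e_j$, and reverse
the order of the points $p_j$. This symmetry takes $\nu_j$ to $\nu_{n-j}$. It
gives subspaces $W_j^-\subset H^0(\cW\otimes L_{\nu_j-\ep}^{-1})$ whose elements
satisfy
$$\beta\xi=w_0v^0+w_1v^1+x_jv,\qquad v^0,v^1\in V_j,\quad v\in V_{j-1}.$$
Here $\xi\mapsto v$ is an isomorphism onto $V_{j-1}$, and $\xi$ takes values in
the image of $\alpha$ over $C$.

Finally, let $\Sigma\subset H^0(\cB)$ be the space of dimension $2k_0+2k_n$
spanned by $z_sV_0$ and $w_sV_n$ ($s=0,1$). Put
$$W=\{\xi\in H^0(\cW):\beta\xi\in\Sigma\}.$$
By (H1) and (\ref{van}), $\cA$ has no cohomology, so $H^0(\cW)=H^0(\cE)$. Then
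(\ref{seq2}) and (H0) give
\begin{equation}\label{dimW}
\dim W\geq h^0(E)+\dim\Sigma-h^1(E)=N-2\kappa(E)+2k_0+2k_n=N+k_0+k_n .
\end{equation}

By (H0), all the sections we have constructed are parallel. So $W$,
$W_j^+\otimes L_{\nu_{j-1}+\ep}$ and $W_j^-\otimes L_{\nu_j-\ep}$ are parallel
subbundles of $\cW$, and the spaces $W$, $W_j^\pm$ inherit inner products.

\begin{lemma}
The instanton $\cW$ is the orthogonal direct sum of these subbundles.
\end{lemma}

\noindent{\bf Proof} Subbundles belonging to different line bundles are
orthogonal, since a line bundle with $c_1\neq0$ has no non-zero parallel
section. Now
$$
\nu_{j-1}+\ep=e_1+\cdots+e_{j-1},\qquad \nu_j-\ep=-(e_{j+1}+\cdots+e_n).
$$
So the only coincidence is that $W_1^+$, $W_n^-$ and $W$ all belong to the
trivial bundle.

Let $\xi\in W_1^+$ and $\xi'\in W+W_n^-$. By Lemma~\ref{split}(b),
$\xi|_{\bar C}=\alpha(a)$ for some $a\in H^0(\bar C,\cA)$. By (L1), $\cA_0$ has
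degree $-1$ on $\bar C$, so $a$ has no component in $V_0$. At a point $[\pi]$ of
$\bar C$,
$$
\langle\xi,\xi'\rangle=\langle a,\alpha(\pi)^*\xi'\rangle
=-\langle a,\beta(J\pi)\xi'\rangle .
$$
The point $[J\pi]$ lies on $C$, where $w$ and $x_n$ vanish. Hence
$\beta(J\pi)\xi'$ has components only in $V_0$, and
$\langle\xi,\xi'\rangle=0$. Thus $W_1^+$ is orthogonal to $W$ and to $W_n^-$. By
symmetry $W_n^-$ is orthogonal to $W$.

By (\ref{dimW}), the sum of the ranks of the subbundles is at least
$$N+k_0+k_n+\sum_{j=1}^n(k_j+k_{j-1})=N+2\sum_{j=0}^nk_j=\rk\cW .$$
So they span $\cW$. QED

\vspace{8pt}
We can now read off the discrete bow. Define $T_j^*$ and $-U_j^*$ to be the
isomorphisms $\xi\mapsto v$ on $W_j^+$ and $W_j^-$ respectively. By construction
$\beta$ has the form (\ref{beta}), except that the entry $-T_j^*B_j(w)$ is
replaced by $-T_j^*B_j'(w)$, for a pencil $B_j'$ not yet known to equal $B_j$.

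Since $\alpha=-\beta^\dagger$, the block of $\beta\alpha$ from $V_{j-1}$ to
$V_j$ is
$$y_jT_j^*\big(B_j(w)-B_j'(w)\big)U_j .$$
When $n=1$ there is an additional term $-G^*(w)F(w)$. That term vanishes
separately, as one sees by restricting to $\bar C$, where $y_1=0$ and $[w]$
takes every value. So $\beta\alpha=0$ implies $B_j'=B_j$, and $\alpha$ has the
form (\ref{alpha}). The remaining blocks of $\beta\alpha=0$ are (\ref{bow1}) and
(\ref{bow2}). The bow is non-degenerate because $h>0$, and its instanton is $E$.

\subsection{Uniqueness}

Now start with any non-degenerate discrete bow, and let $(E,\psi,f)$ be the
triple given by Proposition~\ref{prop}.

\begin{lemma}\label{iso}
Each $\psi_i:V_i\to\cH_i(E)$ is an isomorphism.
\end{lemma}

\noindent{\bf Proof} It is injective by Lemma~\ref{positive}. To compare
dimensions, tensor (\ref{AWB}) with $\cB_i^{-1}$ and take Euler characteristics.
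The first term contributes nothing, by (H2). By (H0),
$\chi(\cB_j\otimes\cB_i^{-1})=1-|i-j|$.

Write $t_+=\max(t,0)$. By (H1), the line bundle accompanying $W_j^+$ in
(\ref{VW}) contributes $-(j-i-1)_+$. The one accompanying $W_{j+1}^-$
contributes $-(i-j-1)_+$, and the trivial bundle contributes $0$. Both $W_j^+$
and $W_{j+1}^-$ have dimension $k_j$. Therefore
$$
\dim\cH_i(E)=-\chi(E\otimes\cB_i^{-1})
=\sum_jk_j\big[(|i-j|-1)_++1-|i-j|\big]=k_i .
$$
This proves the lemma. QED

\vspace{8pt}
Lemma~\ref{iso} and (\ref{index}) give the Chern classes stated in
Theorem~\ref{th1}, and the rank is immediate from (\ref{VW}).

Consider a second non-degenerate bow, distinguished by primes, and an
isomorphism of instantons $u:E\to E'$. Suppose first that $u$ is induced by an
equivalence which acts on $\cV$ by $\gamma=\bigoplus\gamma_j$. Then
$h=\gamma^*h'\gamma$, and the formula for $\psi$ in Proposition~\ref{prop} gives
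\begin{equation}\label{gamma}
\psi'_j=u\,\psi_j\gamma_j^* .
\end{equation}
By Lemma~\ref{iso} this determines $\gamma$. The equivalence acts on
$\cW=E\oplus(\Sp^+\otimes\cV)$ by $u\oplus(1\otimes\gamma)$, so it is unique.

For a general $u$, define $\gamma$ by (\ref{gamma}). Then
$\rho'=\gamma\rho\gamma^*$, and hence $f'=\gamma f\gamma^*$ by uniqueness for
(\ref{laplace}). It follows that $u\oplus(1\otimes\gamma):\cW\to\cW'$ is
unitary, preserves the connections (\ref{conn}), and intertwines $\alpha$ with
$\alpha'$. Being parallel, it preserves the summand belonging to each line
bundle.

It remains to separate the three pieces of the trivial summand
$W\oplus W_1^+\oplus W_n^-$. By (\ref{alpha}), $W_1^+$ is the projection to this
summand of $\alpha(V_1)$ at any point of $\bar C$. Likewise $W_n^-$ is the
projection of $\alpha(V_{n-1})$ at any point of $C$, and $W$ is the orthogonal
complement of these two. So all three are preserved. Comparing coefficients in
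(\ref{alpha}), we obtain an equivalence of discrete bows which induces $u$. This
completes the proof of Theorem~\ref{th1}.

\section{Application to hyperbolic monopoles}\label{monopoles}

\subsection{The circle action}

Here we prove Theorem~\ref{th2}. Let $\fa$, $\fb$ and $\fd_j$ be the line
bundles of which $w$, $z$ and $x_j$ are sections. By (L2) and (L3), we can lift
the circle action to them so that these sections are invariant. Then $y_j$ is an
invariant section of $\fa\fb\fd_j^{-1}$. We have
$$
\cA_j=\fa^{j-1}\fd_1^{-1}\cdots\fd_j^{-1},\quad
L_{\nu_{j-1}+\ep}=\cA_{j-1}\fa,\quad L_{\nu_j-\ep}=\cA_j\fb,\quad
\cB_j=\cA_j\fa\fb ,
$$
and we use these formulae to make all four bundles equivariant. On the bundles
of degree zero the lifts preserve the connection, by (H0). They also preserve
the metric, since the circle has no non-trivial positive character.

With these lifts $\cA_0\fa$ is equivariantly trivial. The bundle $\cA_n\fb$ is
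trivial too, but the circle acts on it with weight one. Indeed, over $\bar C$
the bundles $\fa$ and $\fd_j$ have weight zero, because they have invariant
sections which do not vanish there. The normal bundle of $\bar C$ is
$\fb^{\oplus2}$, so $\fb$ has weight one by (L4).

Consequently, moving the monad of a discrete bow by an element of the circle has
the sole effect of multiplying $G$ by a phase. By the statement about
isomorphisms in Theorem~\ref{th1}, a lift of the action to $E$ is the same thing
as a circle action on the spaces of the bow for which $G$ raises weights by one
and the other maps are invariant. (The action on the bow is continuous by
(\ref{gamma}).) Such an action is a grading, once the auxiliary inner products
are chosen to be invariant. Equivariant isomorphisms correspond in the same way
to graded equivalences. This proves the bijection.

To find the masses, restrict the monad to $\bar C$, which projects
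diffeomorphically onto the fixed sphere; degrees on that sphere are computed on
$\bar C$. On this curve $z=y_j=0$ and $x_j\neq0$. The isomorphisms $x_jT_j$ in
(\ref{alpha}) and $x_jU_j^*$ in (\ref{beta}) can then be used to cancel all the
$W_j^\pm$. What remains is a monad on $\IP_1$, whose part of weight $r$ is
\begin{equation}\label{boundary}
V_{0,r}\otimes\cO(-1)\xrightarrow{\;F(w)\;}W_r\otimes\cO
\xrightarrow{\;G^*(w)\;}V_{n,r-1}\otimes\cO(1).
\end{equation}
In particular $F(w)$ is injective and $G^*(w)$ is surjective for every
$w\neq0$. The cohomology of (\ref{boundary}) has rank $N_r$ and degree
$k_{0,r}-k_{n,r-1}$.

The twistor line over $p_j$ is fixed pointwise, by (L2). The sections $w_0$,
$z_0$ and $x_i$ ($i\neq j$) do not vanish identically on it, so their bundles
have weight zero there. Since $\cA_n\fb$ has weight one, $\fd_j$ has weight
$-1$. Thus $\cA_i$, $\cA_i\fa$, $\cA_i\fb$ and $\cB_i$ have weight one if
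$i\geq j$, and weight zero otherwise.

Put $\chi_i=\sum_rk_{i,r}\tau^r$. In the character of $\cW-\cA-\cB$ most terms
cancel, and the character of $E$ over $p_j$ is
$$
\sum_r(\dim W_r)\tau^r-\chi_0-\tau\chi_n+(1-\tau)(\chi_j-\chi_{j-1}).
$$
The coefficient of $\tau^r$ is the multiplicity stated in Theorem~\ref{th2}.

\subsection{Spectral curves}

We turn to Theorem~\ref{th3}. On the anti-diagonal $M_{0,r}=F(w)^*F(w)$, which
is positive definite by (\ref{boundary}). For any matrix $B$ and number $P>0$,
the matrix $P-B^*B$ is positive definite if and only if $P-BB^*$ is. So
(\ref{bow2}) shows that every $M_{j,r}$ is positive definite on the
anti-diagonal. This proves the first assertion.

If $N_r=0$, then (\ref{boundary}) is a short exact sequence, and so is its
adjoint. In particular $k_{0,r}=k_{n,r-1}$. Consider the map
$$
\big(F(w),G(z)\big):V_{0,r}\otimes\cO(-1,0)\;\oplus\;
V_{n,r-1}\otimes\cO(0,-1)\longrightarrow W_r\otimes\cO
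$$
on $Q$. Dividing first by the image of $G(z)$, by means of $F^*(z)$, shows that
its cokernel is $\cL_{0,r}(0,1)$. Dividing first by the image of $F(w)$, by
means of $G^*(w)$, shows that the cokernel is $\cL_{n,r-1}(1,0)$. The same two
reductions identify its determinant, up to a constant, with $\det M_{0,r}$ and
with $\det M_{n,r-1}$. This proves (a).

Let $B$ be the part of $B_j$ of degree $r$. Part (b) is Sylvester's identity
$$
\det\big(P_j-B(w)B^*(z)\big)=
P_j^{\,k_{j,r}-k_{j-1,r}}\det\big(P_j-B^*(z)B(w)\big).
$$

For (c), note that $B(w)$ and $B^*(z)$ intertwine the two matrices in this
identity. They induce maps
$$\cL_{j-1,r}\to\cL_{j,r}(1,0)\to\cL_{j-1,r}(1,1)$$
whose composite is multiplication by $P_j$. As $S$ is smooth, $\cL_{j-1,r}$ and
$\cL_{j,r}$ are line bundles on $S$ of the same degree $k(k-1)$
\cite[\S2]{MS}. The curve $S$ is irreducible and $P_j$ does not vanish
identically on it. So the first map is non-zero, and its divisor $\Gamma$ has
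degree $k$ and is bounded by $S\cap\Pi_j$. This proves Theorem~\ref{th3}.

\section{Concluding Remarks}

The simplest non-abelian case can be solved by hand. It gives an explicit model,
for every LeBrun metric, of the five-dimensional moduli space in Donaldson's
theorem on definite intersection forms \cite{Do1}.

\begin{example}
The $SU(2)$-instantons with $c_2=1$ correspond to $k_0=\cdots=k_n=1$ and
$\dim W=4$. By (\ref{bow2}) the $M_j$ are proportional positive hermitian forms.
After rescaling the $V_j$, they all equal $P_p$ for a unique $p\in H^3$.

The eigenvalues of $P_j$ relative to $P_p$ are $e^{\pm d_j}$, where $d_j$ is the
distance from $p$ to $p_j$. Since $B_j(w)B_j^*(z)$ is semi-definite of rank at
most one, we must have
$$B_j(w)B_j^*(z)=P_j-e^{-d_j}P_p .$$
This determines $B_j\in\C^2$ up to a phase, and $B_j=0$ exactly when $p=p_j$. We
may take $T_j=U_j=e^{d_j/2}$.

Equation (\ref{bow1}) says that the matrix of products $(G^s)^*F^t$ is
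skew-symmetric, with off-diagonal entries $\pm c$. In coordinates where $p$ is
the identity matrix, the Gram matrix of $F^0,F^1,G^0,G^1$ has eigenvalues
$1\pm|c|$. So $|c|\leq1$.

If $|c|=1$ the bow is degenerate. Otherwise the orthogonal complement of these
four vectors in $W$ would be a trivial subbundle of $E$ of rank two.

If $|c|<1$ the bow is non-degenerate. For suppose that $hv=0$ at some point, with
$v\neq0$, so that $\alpha v=0$ along a whole twistor line. The four vectors are
independent, so $v_0=v_n=0$. Let $v_i$ and $v_l$ be the first and last non-zero
components. By (\ref{alpha}), $x_i$ and $y_{l+1}$ vanish on the line, and hence
so do $P_i$ and $P_{l+1}$. This contradicts (L2).

The moduli space is therefore parametrized by
$$\{(p,B_1,\ldots,B_n,c):|c|<1\}/U(1)^n ,$$
where the $j$-th circle multiplies $B_j$ and $c$ by the same phase. Near the
point $p=p_j$, $c=0$, it is a neighbourhood of the vertex in $\C^3/U(1)$, a cone
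on the complex projective plane. These are Donaldson's $n$ singular points.
\end{example}

Several questions are left open. The discrete bow of an instanton depends on an
ordering of the points $p_j$. Theorem~\ref{th1} gives a bijection between the
equivalence classes for any two orderings, and one would like a direct formula
for it. We have treated only unitary groups and, for monopoles, only integral
masses.

Finally, Proposition~\ref{prop} holds on every compact self-dual manifold of
positive scalar curvature. What is special to LeBrun's metrics is the supply of
degree one divisors used in Lemma~\ref{split}. The twistor spaces of Joyce's
toric metrics \cite{Jo} also contain many such divisors, and it would be
interesting to know whether they are enough for a theorem of the same kind.

\end{document}
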